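\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\half}{\tfrac12}

\begin{document}
\title{Mollifying the Riemann zeta-function beyond length $T^{4/7}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Dirichlet polynomial $M$ of length $T^{0.615}$ for which the mean square of $1-\zeta M$ on the critical line at height $T$ is less than $1.69$. The result is unconditional. It improves on the value $7/4$ that Conrey obtained in 1989 with mollifiers of length up to $T^{4/7}$. The construction uses Selberg weights supported on integers that are either small or have a divisor of convenient size, together with an asymptotic for the second moment of $\zeta$ twisted by factorable polynomials of length up to $T^{66/107}$.
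\end{abstract}

\maketitle

\section{Introduction}

A mollifier is a Dirichlet polynomial $M(s)$ designed so that $\zeta(s)M(s)$ stays close to $1$ on the critical line. Its quality at height $T$ is measured by
$$I(M)=\frac1T\int_T^{2T}\left|1-\zeta(\half+it)M(\half+it)\right|^2dt .$$
The standard choice is Levinson's mollifier
$$M_\theta(s)=\sum_{n\le T^\theta}\frac{\mu(n)}{n^s}\left(1-\frac{\log n}{\theta\log T}\right),$$
and Farmer \cite{Far} predicted that it keeps improving as it gets longer.

\begin{conjecture}[Farmer]\label{farmer}
For every fixed $\theta>0$ we have $I(M_\theta)\to1/\theta$ as $T\to\infty$.
\end{conjecture}

Suitable forms of this conjecture imply that almost all zeros lie on the critical line \cite{Far}, and even the Riemann Hypothesis \cite{BG}. It was proved by Levinson \cite{Lev} for $\theta<1/2$, by Balasubramanian, Conrey and Heath-Brown \cite{BCH} for $\theta<9/17$, and by Conrey \cite{Con} for $\theta<4/7$.

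One may ask more generally how well $\zeta$ can be mollified by any Dirichlet polynomial. Put
$$\mathcal I(\theta)=\limsup_{T\to\infty}\ \inf_M I(M),$$
where $M(s)=\sum_{n\le T^\theta}a_nn^{-s}$ and $a_1=1$. Radziwi\l{}\l{} \cite{Rad} proved that $I(M)\gg1/\theta$ whenever $a_n\ll n^\epsilon$. Conrey's theorem gives $\mathcal I(\theta)\le7/4$ for $\theta\ge4/7$, and to our knowledge no smaller value has been obtained unconditionally for any $\theta$. Results for arbitrary coefficients do not reach this far. The twisted second moment is known for $\theta<17/33$ by Bettin, Chandee and Radziwi\l{}\l{} \cite{BCR}, for $\theta<14/27$ by Dong, Robles and Zeindler \cite{DRZ}, and for $\theta\le0.532$ by Pascadi \cite{Pas3}.

We show that the barrier at $4/7$ can be passed. For $4/7\le w<66/107$ let
$$\alpha_1(w)=2w-1,\qquad \alpha_2(w)=\frac{32-39w}{34},$$
so that $\alpha_1(w)<\alpha_2(w)$. Let $X_1>X_2>\cdots$ be the Poisson--Dirichlet partition of $1$ with parameter $1$. Define $\rho(w)$ to be the probability that, for some finite subsum $S$ of the $X_j$, one of $wS$ and $w(1-S)$ lies in $(\alpha_1(w),\alpha_2(w))$. This models the chance that an integer of size $T^w$ has a divisor between $T^{\alpha_1(w)}$ and $T^{\alpha_2(w)}$.

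\begin{theorem}\label{main}
Let $4/7<\theta<66/107$, and let $\lambda$ be a step function on $(4/7,\theta]$ with $0\le\lambda(w)\le\rho(w)$. Put
$$m=\frac47+\int_{4/7}^\theta\lambda(w)\,dw,\qquad m_1=\frac8{49}+\int_{4/7}^\theta w\lambda(w)\,dw .$$
Then
$$\mathcal I(\theta)\le\frac{m+2m_1}{m^2}-1 .$$
\end{theorem}

The choice $\lambda=0$ returns Conrey's value. A lower bound for $\rho$ gives the following.

\begin{corollary}\label{cor}
We have $\mathcal I(\theta)<7/4$ for every $\theta>4/7$, and
$$\mathcal I(0.615)<1.69 .$$
\end{corollary}

This is at least as good as what Conjecture \ref{farmer} would give at $\theta=0.5917$. Our mollifier is not $M_\theta$, however, and the conjecture itself remains open for $\theta>4/7$. We also claim no new proportion of critical zeros, since more than two thirds is now known by a different method \cite{AF}.

The analytic input is an asymptotic for the twisted second moment in which one of the two twists factors and the other is arbitrary.

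\begin{theorem}\label{moment}
Let $4/7\le\theta<66/107$ and $\alpha_1(\theta)<\alpha<\alpha_2(\theta)$. Let $P_1,P_2,P_3$ be Dirichlet polynomials of lengths at most $T^\alpha$, $T^{\theta-\alpha}$, $T^\theta$ respectively, with coefficients $O_\epsilon(T^\epsilon)$ for every $\epsilon>0$. Write $P_1(s)P_2(s)=\sum_ua_uu^{-s}$ and $P_3(s)=\sum_vc_vv^{-s}$. There is $\delta=\delta(\theta,\alpha)>0$ such that, for every fixed smooth $\psi$ supported on $[1/2,3]$,
\begin{multline*}
\int|\zeta(\half+it)|^2(P_1P_2)(\half+it)\overline{P_3(\half+it)}\,\psi\Big(\frac tT\Big)dt\\
=\sum_{u,v}\frac{a_u\overline{c_v}}{[u,v]}\int\left(\log\frac{t(u,v)^2}{2\pi uv}+2\gamma\right)\psi\Big(\frac tT\Big)dt+O(T^{1-\delta}).
\end{multline*}
\end{theorem}

The proof follows the bilinear method of Deshouillers and Iwaniec \cite{DI2}, on which Conrey's theorem also rests. The exponent $66/107$ comes from the Kim--Sarnak bound, as it does in the work of Pascadi \cite{Pas1} and Lichtman \cite{Lic} on arithmetic progressions.

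Beyond $4/7$, the combinatorial decomposition of $\mu$ used by Conrey contains pieces that do not factor as Theorem \ref{moment} requires, such as products of four variables of equal size. Our main observation is that a good mollifier need not contain such pieces. We keep Levinson's mollifier up to length $T^{4/7}$ and extend it, in the variables that diagonalise Selberg's quadratic form, only on integers that factor well. Restricting Selberg weights to factorable integers is an idea from the study of gaps between primes, due to Motohashi and Pintz \cite{MP} and Zhang \cite{Zha}.

Theorem \ref{moment} is proved in Section \ref{sec:moment}. The mollifier is constructed in Section \ref{sec:main}, and the numerical bound is obtained in Section \ref{sec:cor}.

We write $L=\log T$ and $e(x)=e^{2\pi ix}$, and $a\sim A$ means $A\le a<2A$. In Section \ref{sec:moment}, the small positive number $\epsilon$ need not be the same at each occurrence.

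\section{The Twisted Second Moment}\label{sec:moment}

\subsection{Initial Manipulations}
The reduction to Kloosterman fractions is classical (compare \cite{BCH,Con}), and we include a short derivation. Let $\zeta(s)=\chi(s)\zeta(1-s)$, and define
$$\Phi(x)=e(-x)\psi\Big(\frac{2\pi x}T\Big),\qquad \omega(t)=\chi(\half+it)\widetilde\Phi(\half+it),$$
where $\widetilde\Phi(s)=\int_0^\infty\Phi(x)x^{s-1}dx$. For $T/4\le t\le4T$, stationary phase at $x=t/2\pi$ gives
$$\widetilde\Phi(\half+it)=e^{i(t\log(t/2\pi)-t-\pi/4)}\psi(t/T)+O(1/T),$$
and by Stirling's formula $\chi(\half+it)$ has the opposite phase, up to $O(1/T)$. For all other $t$, integration by parts gives $\widetilde\Phi(\half+it)\ll_j(T+|t|)^{-j}$. Hence
\begin{equation}\label{omega}
\omega(t)=\psi(t/T)+O\big(T^{-1}(1+|t|/T)^{-10}\big).
\end{equation}

\begin{lemma}\label{exact}
For coprime $u,v\le T$,
\begin{multline*}
\sqrt{uv}\int|\zeta(\half+it)|^2\Big(\frac vu\Big)^{it}\omega(t)\,dt
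=\int\Big(\log\frac t{2\pi uv}+2\gamma\Big)\psi\Big(\frac tT\Big)dt\\
+T\sum_\pm\sum_{n\ge1}d(n)\,e\Big(\pm\frac{n\bar u}v\Big)\Psi_\pm\Big(\frac{nT}{uv}\Big)+O(T^{-10}),
\end{multline*}
where $\Psi_\pm$ depend only on $\psi$ and satisfy, for all $j,k\ge0$,
\begin{equation}\label{Psi}
\xi^j\Psi_\pm^{(j)}(\xi)\ll_{j,k,\epsilon}\xi^{-\epsilon}(1+\xi)^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
By Mellin inversion,
$$\sum_nd(n)\Phi\Big(\frac{nu}v\Big)=\frac1{2\pi i}\int_{(2)}\widetilde\Phi(s)\zeta(s)^2\Big(\frac vu\Big)^sds .$$
Move the contour to $\operatorname{Re}s=1/2$. The residue at $s=1$ is negligible, since $\widetilde\Phi(1)$ and $\widetilde\Phi'(1)$ are $O_j(T^{-j})$. As $\zeta(\half+it)^2=\chi(\half+it)|\zeta(\half+it)|^2$, the left side of the lemma equals
$$2\pi u\sum_nd(n)\,e\Big(-\frac{nu}v\Big)\psi\Big(\frac{2\pi nu}{vT}\Big)+O(T^{-10}).$$
Voronoi's formula \cite[Section 4.5]{IK} states that, for smooth $F$ compactly supported in $(0,\infty)$,
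\begin{multline*}
\sum_nd(n)e\Big(-\frac{nu}v\Big)F(n)=\frac1v\int\Big(\log\frac x{v^2}+2\gamma\Big)F(x)\,dx\\
+\frac1v\sum_\pm\sum_nd(n)e\Big(\pm\frac{n\bar u}v\Big)\int F(x)\mathcal B_\pm\Big(\frac{4\pi\sqrt{nx}}v\Big)dx,
\end{multline*}
with $\mathcal B_+=-2\pi Y_0$ and $\mathcal B_-=4K_0$. The substitution $x=tv/(2\pi u)$ gives the stated formula with
$$\Psi_\pm(\xi)=\int\psi(y)\mathcal B_\pm\big(\sqrt{8\pi\xi y}\big)dy .$$
The bound \eqref{Psi} follows from the series for the Bessel functions when $\xi\le1$. When $\xi>1$ it follows from their asymptotic expansions and integration by parts.
\end{proof}

\subsection{The Main Proposition}
We use the following bound for incomplete Kloosterman sums.

\begin{lemma}\label{DI}
Let $g$ be a fixed smooth function compactly supported in $(0,\infty)^2$, let $C,D,K,R\ge1$, and let $b_{k,r}$ be complex numbers. Then
$$\sum_{r\sim R}\ \sum_{0<|k|\le K}b_{k,r}\sum_{\substack{c,d\\(rd,c)=1}}g\Big(\frac cC,\frac dD\Big)e\Big(\frac{k\overline{rd}}c\Big)\ll(CDKR)^\epsilon\Big(\sum_{k,r}|b_{k,r}|^2\Big)^{1/2}\mathcal J,$$
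where, with $\vartheta=7/64$,
$$\mathcal J^2=D^2KR+\Big(1+\frac CR\Big)^{4\vartheta}C(C+DR)(R+K).$$
\end{lemma}

With $\vartheta=1/4$ this follows from the case $S=1$ of Theorem 12 of Deshouillers and Iwaniec \cite{DI1}. The version above is the case $S\asymp1$, with arbitrary coefficients, of Pascadi's bound for incomplete Kloosterman sums in \cite{Pas2}, combined with the Kim--Sarnak eigenvalue bound \cite[Appendix 2]{Kim}.

\begin{proposition}\label{typeII}
Let $\theta,\alpha$ be as in Theorem \ref{moment}. There is $\delta>0$ such that the following holds for all sufficiently small $\epsilon>0$. Suppose that
$$1\le A\le T^\alpha,\quad 1\le B\le T^{\theta-\alpha},\quad 1\le V\le T^\theta,\quad N=ABVT^{\epsilon-1}\ge1,$$
and that $|\nu_n|,|x_a|,|y_b|,|z_v|\le1$. Then
$$\mathcal S:=\sum_{n\le N}\sum_{a\sim A}\sum_{b\sim B}\sum_{\substack{v\sim V\\(ab,v)=1}}\nu_nx_ay_bz_v\,e\Big(\pm\frac{n\overline{ab}}v\Big)\ll ABVT^{-\delta}.$$
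\end{proposition}

\begin{proof}
We have $BV\le T^{2\theta-\alpha}$ and $2\theta-\alpha<1$, so $N\le A$. Choose $g\ge0$ with $g\ge1$ on $[1,2]^2$. By the Cauchy--Schwarz inequality in $b$ and $v$,
$$|\mathcal S|^2\ll BV\sum_{n,n',a,a'}\nu_n\overline{\nu_{n'}}x_a\overline{x_{a'}}\sum_{\substack{b,v\\(aa'b,v)=1}}g\Big(\frac vV,\frac bB\Big)e\Big(\pm\frac{(na'-n'a)\overline{aa'b}}v\Big).$$
There are $O(NAT^\epsilon)$ quadruples with $na'=n'a$, and they contribute $O(B^2V^2NAT^\epsilon)$.

Group the remaining quadruples according to $k=na'-n'a$ and $r=aa'$, and call the resulting coefficients $b_{k,r}$. By the divisor bound,
$$\sum_{k,r}|b_{k,r}|^2\ll T^\epsilon\sum_{a,a'\sim A}\#\{n_1,n_2,n_1',n_2'\le N:(n_1-n_2)a'=(n_1'-n_2')a\}.$$
Here $n_1-n_2$ is a multiple of $a/(a,a')$ and determines $n_1'-n_2'$. The right side is therefore
$$\ll T^\epsilon N^2\sum_{a,a'\sim A}\Big(1+\frac{N(a,a')}A\Big)\ll T^\epsilon N^2A^2 .$$
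Apply Lemma \ref{DI} with $C=V$, $D=B$, $R\asymp A^2$ and $K=2NA\ll R$. This gives
$$\frac{|\mathcal S|^2}{(ABV)^2}\ll T^\epsilon\Big(\frac NA+\frac{N\mathcal J}{ABV}\Big)\ll T^\epsilon\,\frac{BV+\mathcal J}T,$$
where
$$\mathcal J^2\ll A^4B^3VT^{\epsilon-1}+A^2V^2+A^4BV+A^{9/8}V^{39/16}+A^{25/8}BV^{23/16}.$$
Each term increases with $A$, $B$ and $V$. Apart from $\epsilon$, the largest exponents of $T$ that they attain are
$$\alpha+4\theta-1,\quad 2\alpha+2\theta,\quad 3\alpha+2\theta,\quad \frac{18\alpha+39\theta}{16},\quad \frac{34\alpha+39\theta}{16}.$$
It remains to check that all five are less than $2$. For the last two this follows from $\alpha<\alpha_2(\theta)$. For the second and third, $3\alpha+2\theta<(96-49\theta)/34\le2$ because $\theta\ge4/7$. For the first, use $\alpha<2/7$ and $\theta<5/8$.
\end{proof}

\subsection{Proof of Theorem \ref{moment}}
By \eqref{omega}, the convexity bound and the mean value theorem for Dirichlet polynomials, replacing $\psi(t/T)$ by $\omega(t)$ changes the integral by $O(T^{1/2+\epsilon})$. Expand the polynomials, remove the greatest common divisor $h$ of the two indices, and apply Lemma \ref{exact}. The first term of the lemma gives the main term of the theorem. The second gives
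\begin{equation}\label{off}
T\sum_\pm\sum_{h\le T}\frac1h\sum_{(u,v)=1}\frac{a_{hu}\overline{c_{hv}}}{uv}\sum_nd(n)e\Big(\pm\frac{n\bar u}v\Big)\Psi_\pm\Big(\frac{nT}{uv}\Big).
\end{equation}
Let $p_1(\cdot)$ and $p_2(\cdot)$ be the coefficients of $P_1$ and $P_2$. Sorting the factorisations of $hu$ by the greatest common divisor $h_1$ of $h$ and the first factor, we find
$$a_{hu}=\sum_{h_1h_2=h}\ \sum_{\substack{ab=u\\(a,h_2)=1}}p_1(h_1a)p_2(h_2b).$$

Fix $h_1,h_2$ and split into dyadic ranges $a\sim A$, $b\sim B$, $v\sim V$. By \eqref{Psi}, the terms with $n>ABVT^{\epsilon-1}$ are negligible. Also by \eqref{Psi}, the Mellin transform of $\Psi_\pm$ decays rapidly on the line $\operatorname{Re}s=\epsilon$, so Mellin inversion separates $n,a,b,v$ at a cost of $T^\epsilon$. Proposition \ref{typeII} now shows that each piece of \eqref{off} is $O(T^{1-\delta+\epsilon}/h)$. Summing over $h_1,h_2,A,B,V$ and decreasing $\delta$ completes the proof. \qed

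\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{The Quadratic Form}
We first write the main term in Selberg's variables. A similar calculation, due to Soundararajan, appears in \cite{Rad}. For real functions $f,f'$ on the square-free integers $r\le T$, put
$$\langle f,f'\rangle=\frac1L\sum_{r\le T}\frac{\mu^2(r)}{\phi(r)}f(r)f'(r),\qquad \|f\|^2=\langle f,f\rangle,\qquad \mathcal Df(r)=\sum_{p\mid r}\frac{\log p}Lf\Big(\frac rp\Big).$$
We call $\langle\mathbf 1_{\mathcal R},1\rangle$ the \emph{mass} of a set $\mathcal R$. Define
$$E_r(s)=\frac1{\phi(r)}\prod_{p\mid r}(1-p^{1-s}),\qquad M[f](s)=\frac1L\sum_{r\le T}\mu^2(r)f(r)E_r(s).$$
If $M[f](s)=\sum_ub_uu^{-s}$, then $b_u=\mu(u)uL^{-1}\sum_{u\mid r}\mu^2(r)f(r)/\phi(r)$, and M\"obius inversion gives
\begin{equation}\label{inv}
z_r:=\sum_{r\mid u}\frac{b_u}u=\frac{\mu(r)f(r)}{\phi(r)L}.
\end{equation}
Conversely, every real Dirichlet polynomial supported on square-free $u\le T$ equals $M[f]$ for the $f$ determined by \eqref{inv}. If $M[f']$ has coefficients $b'_v$, define the symmetric bilinear form
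$$Q(f,f')=\sum_{u,v}\frac{b_ub'_v}{[u,v]}\log\frac{T(u,v)^2}{uv}.$$

\begin{lemma}\label{form}
We have $b_1=\langle f,1\rangle$ and $\sum_{u,v}b_ub'_v/[u,v]=\langle f,f'\rangle/L$. Moreover
$$Q(f,f)=\|f\|^2+2\langle f,\mathcal Df\rangle+O\Big(\frac{\log L}L\|f\|^2\Big),$$
and $Q(f,f')\ll\|f\|\,\|f'\|$.
\end{lemma}

\begin{proof}
The first claim is immediate. The second follows from \eqref{inv} and $(u,v)=\sum_{r\mid(u,v)}\phi(r)$. By symmetry,
$$Q(f,f)=\|f\|^2-2\sum_{u,v}\frac{b_ub_v}{[u,v]}\log\frac u{(u,v)}.$$
Since $u$ is square-free, $\log(u/(u,v))$ is the sum of $\log p$ over the primes with $p\mid u$ and $p\nmid v$. The last double sum is therefore
$$\sum_p\log p\sum_{p\nmid r}\phi(r)z_{rp}(z_r-z_{rp})
=-\frac1{L^2}\sum_{n\le T}\frac{\mu^2(n)f(n)}{\phi(n)}\sum_{p\mid n}\log p\,\Big(f\Big(\frac np\Big)+\frac{f(n)}{p-1}\Big),$$
where $n=rp$. As $\sum_{p\mid n}(\log p)/(p-1)\ll\log L$, this gives the formula for $Q(f,f)$.

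By the Cauchy--Schwarz inequality, $\mathcal Df(n)^2\le L^{-1}\sum_{p\mid n}f(n/p)^2\log p$. Hence
$$\|\mathcal Df\|^2\le\|f\|^2\sum_{p\le T}\frac{\log p}{(p-1)L}\ll\|f\|^2 .$$
Thus $Q(f,f)\ll\|f\|^2$, and the last claim follows by polarisation.
\end{proof}

Fix $0<\theta_0<4/7$, let $y=T^{\theta_0}$, and let $\mathbf 1_y$ be the indicator function of $r\le y$. Define $f_0$ by $M[f_0]=\theta_0M_{\theta_0}$.

\begin{lemma}\label{lev}
We have $\|f_0-\mathbf 1_y\|^2\ll1/L$.
\end{lemma}

\begin{proof}
Clearly $f_0(r)=0$ for $r>y$. For $r\le y$, \eqref{inv} gives
$$f_0(r)=\frac{\phi(r)}r\sum_{\substack{k\le y/r\\(k,r)=1}}\frac{\mu(k)}k\log\frac y{rk}=1+O\Big(\frac{\sigma_{-1/2}(r)}{\log^2(2y/r)}\Big),$$
where $\sigma_{-1/2}(r)=\sum_{d\mid r}d^{-1/2}$. The second equality is a standard consequence of the prime number theorem; see \cite{Gra}. Since $\sigma_{-1/2}(r)^2$ is bounded on average, the lemma follows by summing over dyadic ranges of $y/r$.
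\end{proof}

We also need the first moment. For $T\le t\le2T$ we have $\zeta(\half+it)=\sum_{n\le T}n^{-1/2-it}+O(T^{-1/2})$ by \cite[Theorem 4.11]{Tit}. Let $M$ have length $T^\theta$ with $\theta<1$, coefficients $T^{o(1)}$ and constant term $1$. Termwise integration and the mean value theorem give $\int_T^{2T}(\zeta M)(\half+it)dt=T+O(T^{(1+\theta)/2+o(1)})$. Hence
\begin{equation}\label{first}
I(M)=\frac1T\int_T^{2T}|(\zeta M)(\half+it)|^2dt-1+o(1).
\end{equation}
Conrey's theorem (\cite{Con}; see \cite{Rad} for this formulation) says that $I(M_{\theta_0})\to1/\theta_0$. On the other hand, $\mathcal D\mathbf 1_y(r)=(\log r)/L$ for $r\le y$, and
\begin{equation}\label{mass}
\sum_{r\le x}\frac{\mu^2(r)}{\phi(r)}=\log x+O(1).
\end{equation}
So \eqref{first} and Lemmas \ref{form} and \ref{lev} give
\begin{equation}\label{conrey}
\frac1T\int_T^{2T}|(\zeta M[f_0])(\half+it)|^2dt=\theta_0+\theta_0^2+o(1)=Q(f_0,f_0)+o(1).
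\end{equation}

\subsection{The Factorable Integers}
Let $K\ge1$ be an integer and $\eta>0$. Given integers $j_1>\cdots>j_K\ge1$ and $j_0\ge0$, the corresponding \emph{cell} $\mathcal C$ is the set of products $p_1\cdots p_Kn$ in which
$$T^{j_i\eta}<p_i\le T^{(j_i+1)\eta},\qquad T^{j_0\eta}<n\le T^{(j_0+1)\eta},$$
the $p_i$ are prime, and $n$ is square-free with no prime factor above $T^{j_K\eta}$. The $p_i$ are the $K$ largest prime factors of the product, so cells with the same $K,\eta$ and different indices are disjoint.

Put $\theta(\mathcal C)=\sum_{i=0}^K(j_i+1)\eta$. We call $\mathcal C$ \emph{admissible} if $4/7\le\theta(\mathcal C)<66/107$ and some subsum of the numbers $(j_i+1)\eta$, $0\le i\le K$, lies strictly between $\alpha_1(\theta(\mathcal C))$ and $\alpha_2(\theta(\mathcal C))$. This condition does not involve $T$, and for given $K,\eta$ only finitely many cells satisfy it.

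Since $E_r(s)$ is multiplicative in $r$, the polynomial $M[\mathbf 1_{\mathcal C}]$ is a product of $K+1$ Dirichlet polynomials, of lengths at most $T^{(j_i+1)\eta}$ and with coefficients $O(L^2)$. If $\mathcal C$ is admissible, we can group these factors to obtain
\begin{equation}\label{factor}
M[\mathbf 1_{\mathcal C}]=P_1P_2,
\end{equation}
where $P_1,P_2$ satisfy the hypotheses of Theorem \ref{moment} with $\theta=\theta(\mathcal C)$.

\begin{lemma}\label{cells}
Let $4/7\le w'<w''<66/107$ and $\epsilon>0$. There are $K$ and $\eta$ such that, for large $T$, the admissible cells contained in $(T^{w'},T^{w''}]$ have total mass at least $\int_{w'}^{w''}\rho(w)dw-\epsilon$.
\end{lemma}

\begin{proof}
Choose $r\in(T^{w'},T^{w''}]$ at random with weight $\mu^2(r)/\phi(r)$. Put $w=(\log r)/L$ and $u_i=(\log p_i)/L$, where $p_1>p_2>\cdots$ are the prime factors of $r$ and $u_i=0$ once these are exhausted. By \eqref{mass} and Mertens' theorem, $w$ is asymptotically uniform on $(w',w'')$, and given $w$ the $k$-point correlation measure of the $u_i$ tends to $\prod_{i\le k}du_i/u_i$ on $u_1+\cdots+u_k<w$. These are the correlation measures of the Poisson--Dirichlet partition of $w$. So, as in Billingsley's theorem \cite{Bil,DG}, the vector $(w,u_1,\dots,u_{K+1})$ converges in distribution to $(w,wX_1,\dots,wX_{K+1})$, with $w$ independent of the $X_i$.

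Let $\Omega$ be the open set defined by the following conditions:
\begin{itemize}
\item $w'+\delta<w<w''-\delta$;
\item $u_i-u_{i+1}>\delta$ for $i\le K$, and $u_{K+1}>\delta$;
\item some subsum of $u_1,\dots,u_K,\ w-u_1-\cdots-u_K$ lies in $(\alpha_1(w)+\delta,\alpha_2(w)-\delta)$.
\end{itemize}
As $\delta\to0$ and then $K\to\infty$, the probability of $\Omega$ under the limiting law tends to $(w''-w')^{-1}\int_{w'}^{w''}\rho$. We may therefore fix $K$ and $\delta$ so that, for large $T$, the integers whose vector lies in $\Omega$ have mass at least $\int_{w'}^{w''}\rho-\epsilon$.

Take $\eta=\delta/(10(K+1))$. By the second condition, each such integer lies in a cell $\mathcal C$. Rounding up to multiples of $\eta$ changes $w$ and every subsum by at most $\delta/10$, and $\alpha_1,\alpha_2$ have slopes at most $2$ in absolute value. By the other two conditions, $\mathcal C$ is admissible and is contained in $(T^{w'},T^{w''}]$.
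\end{proof}

\subsection{Combining the Pieces}
Let $0<\epsilon<1/2$ and take $\theta_0=4/7-\epsilon$. Choose a partition $4/7=w_0<\cdots<w_J=\theta$ of mesh at most $\epsilon$ such that $\lambda$ has a constant value $\lambda_i$ on each $(w_{i-1},w_i)$. Apply Lemma \ref{cells} to each interval with $\lambda_i>0$, and multiply the indicator function of the resulting cells by a suitable number in $[0,1]$. For large $T$ we obtain a function $g$ with the following properties:
\begin{itemize}
\item $0\le g\le1$, and $g$ is supported on $(T^{4/7},T^\theta]$;
\item $g$ is a linear combination of $O(1)$ indicators of disjoint admissible cells;
\item the range $T^{w_{i-1}}<r\le T^{w_i}$ contributes exactly $(1-\epsilon)\lambda_i(w_i-w_{i-1})$ to $\langle g,1\rangle$.
\end{itemize}
Our mollifier is
$$M=\frac{M[f_0]+M[g]}{\beta},\qquad \beta=\theta_0+\langle g,1\rangle=m+O(\epsilon).$$
It has length at most $T^\theta$, constant term $1$ and coefficients $T^{o(1)}$.

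By \eqref{factor}, Theorem \ref{moment} applies to the pair $M[\mathbf 1_{\mathcal C}]$, $M[f_0]$ for each admissible cell $\mathcal C$. It also applies to any pair of admissible cells: we factor the one with the larger value of $\theta(\mathcal C)$ and use the other as $P_3$. By Lemma \ref{form}, the part of the main term involving $\log(t/2\pi T)+2\gamma$ is $O(T/L)$. Hence, for $f'\in\{f_0,g\}$ and fixed real $\psi$,
\begin{equation}\label{smooth}
\frac1T\int\big(|\zeta|^2M[g]\overline{M[f']}\big)(\half+it)\,\psi\Big(\frac tT\Big)dt=Q(g,f')\int\psi(x)dx+o(1).
\end{equation}

The same holds with $\psi$ replaced by $\mathbf 1_{[1,2]}$. To see this, take smooth $0\le\psi^-\le\mathbf 1_{[1,2]}\le\psi^+$ with $\int(\psi^+-\psi^-)\le\tau$. By the Cauchy--Schwarz inequality, the left sides of \eqref{smooth} for $\mathbf 1_{[1,2]}$ and for $\psi^-$ differ by at most
$$\Big(\frac1T\int|\zeta M[g]|^2(\psi^+-\psi^-)\Big(\frac tT\Big)dt\Big)^{1/2}\Big(\frac1T\int_T^{2T}|\zeta M[f']|^2dt\Big)^{1/2}.$$
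This is $O(\tau^{1/2})+o(1)$ by \eqref{smooth}, \eqref{conrey} and Lemma \ref{form}, and $\tau$ is arbitrary.

Put $f=\mathbf 1_y+g$. Adding \eqref{conrey} and using Lemmas \ref{form} and \ref{lev}, we obtain
$$\frac{\beta^2}T\int_T^{2T}|(\zeta M)(\half+it)|^2dt=Q(f_0+g,f_0+g)+o(1)=\|f\|^2+2\langle f,\mathcal Df\rangle+o(1).$$
Since $0\le f\le1$, we have $\mathcal Df(r)\le(\log r)/L$. By \eqref{mass},
\begin{align*}
\|f\|^2&\le\langle f,1\rangle=m+O(\epsilon)+o(1),\\
\langle f,\mathcal Df\rangle&\le\frac{\theta_0^2}2+\sum_iw_i\lambda_i(w_i-w_{i-1})+o(1)=m_1+O(\epsilon)+o(1).
\end{align*}
So \eqref{first} gives $\mathcal I(\theta)\le(m+2m_1)/m^2-1+O(\epsilon)$. Letting $\epsilon\to0$ proves Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

For $4/7<w<66/107$ write
$$x=\frac{\alpha_1(w)}w=2-\frac1w,\qquad x'=\frac{\alpha_2(w)}w=\frac{25-32x}{34},\qquad \kappa=x'-x .$$
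Then $1/4<x<x'<1/2$, and $1-2x'<x-\kappa$, the latter being equivalent to $x>1/4$. Let $W=(x,x')$ and $W'=(1-x',1-x)$. By definition, $\rho(w)$ is the probability that some finite subsum of the $X_j$ lies in $W\cup W'$. These intervals shrink as $w$ grows, so $\rho$ is non-increasing.

\begin{lemma}\label{prob}
We have $\rho(w)\ge\rho_0(w)$, where
$$\rho_0(w)=1-x-\frac x{x'}\left(1-2x'-\kappa\log\Big(1+\frac{1-2x'}\kappa\Big)\right)-\frac{x(1-x')}{x'(1-x)}\left(x-\kappa\log\frac x\kappa-\frac{\kappa^2}{2x}\right).$$
\end{lemma}

\begin{proof}
List the $X_j$ in size-biased order, and let $R_k$ be $1$ minus the sum of the first $k$ of them. Then $R_k$ is the product of the first $k$ terms of a sequence of independent uniform variables on $(0,1)$; see \cite{DG}. Thus $s=R_1$ is uniform, and given $s$ the points $R_2,R_3,\dots$ form a Poisson process on $(0,s)$ with intensity $dz/z$. This process misses an interval $(a,b)\subset(0,s)$ with probability $a/b$.

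The numbers $1-R_k$ and $s-R_k$ are finite subsums, and $W\cup W'$ is symmetric about $1/2$. So if no finite subsum lies in $W\cup W'$, then $s\notin W\cup W'$, and the process misses $W$, $W'$, $s-W$ and $s-W'$. There are three ranges of $s$ to consider.
\begin{itemize}
\item The range $s<x$ has probability $x$.
\item Let $s=x'+t$ with $0<t<1-2x'$. Then $s-W=(t,t+\kappa)$, so the process misses the disjoint intervals $W$ and $(t,\min(t+\kappa,x))$.
\item Let $s=1-x+t$ with $0<t<x$. Then $s-W'=(t,t+\kappa)$, so the process misses the disjoint intervals $W$, $W'$ and $(t,\min(t+\kappa,x))$.
\end{itemize}
It follows that
$$1-\rho(w)\le x+\frac x{x'}H(1-2x')+\frac{x(1-x')}{x'(1-x)}H(x),\qquad H(v)=\int_0^v\frac{t\,dt}{\min(t+\kappa,x)}.$$
Finally, $H(v)=v-\kappa\log(1+v/\kappa)$ for $v\le x-\kappa$, and $H(x)=x-\kappa\log(x/\kappa)-\kappa^2/(2x)$.
\end{proof}

The following table gives $\rho_0$ to four decimal places at nine points $w_1,\dots,w_9$, together with numbers $\lambda_i<\rho_0(w_i)$.
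$$
\begin{array}{c|ccccccccc}
w_i&.575&.580&.585&.590&.595&.600&.605&.610&.615\\ \hline
\rho_0(w_i)&.6907&.6628&.6297&.5892&.5385&.4737&.3887&.2731&.1017\\
\lambda_i&.690&.662&.629&.588&.538&.473&.388&.272&.101
\end{array}
$$
Put $w_0=4/7$ and $\lambda(w)=\lambda_i$ on $(w_{i-1},w_i]$. As $\rho$ is non-increasing, Lemma \ref{prob} shows that $\lambda\le\rho$. For this choice $m>0.59214$ and $m_1<0.17545$. The bound in Theorem \ref{main} decreases with $m$ and increases with $m_1$, so
$$\mathcal I(0.615)\le\frac{0.59214+2\times0.17545}{0.59214^2}-1<1.6896 .$$

For the first assertion of the corollary, let $\delta>0$ be small and take $\lambda=1/2$ on $(4/7,4/7+\delta]$, which the table permits. Then $m=4/7+\delta/2$ and $2m_1=m^2+\delta^2/4$, so
$$\mathcal I(4/7+\delta)\le\frac1m+\frac{\delta^2}{4m^2}=\frac74-\frac{49}{32}\delta+O(\delta^2)<\frac74 .$$
Since $\mathcal I$ is non-increasing, this completes the proof. \qed

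\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{BCH} R. Balasubramanian, J. B. Conrey and D. R. Heath-Brown, \emph{Asymptotic mean square of the product of the Riemann zeta-function and a Dirichlet polynomial}, J. Reine Angew. Math. 357 (1985), 161--181.

\bibitem{BCR} S. Bettin, V. Chandee and M. Radziwi\l{}\l{}, \emph{The mean square of the product of the Riemann zeta-function with Dirichlet polynomials}, J. Reine Angew. Math. 729 (2017), 51--79.

\bibitem{BG} S. Bettin and S. M. Gonek, \emph{The $\theta=\infty$ conjecture implies the Riemann hypothesis}, Mathematika 63 (2017), 29--33.

\bibitem{Bil} P. Billingsley, \emph{On the distribution of large prime divisors}, Period. Math. Hungar. 2 (1972), 283--289.

\bibitem{Con} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. 399 (1989), 1--26.

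\bibitem{DI1} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982), 219--288.

\bibitem{DI2} J.-M. Deshouillers and H. Iwaniec, \emph{Power mean-values for Dirichlet's polynomials and the Riemann zeta-function, II}, Acta Arith. 43 (1984), 305--312.

\bibitem{DRZ} A. Dong, N. Robles and D. Zeindler, \emph{Bilinear forms with Kloosterman fractions and applications}, arXiv:2601.00292.

\bibitem{DG} P. Donnelly and G. Grimmett, \emph{On the asymptotic distribution of large prime factors}, J. London Math. Soc. (2) 47 (1993), 395--404.

\bibitem{Far} D. W. Farmer, \emph{Long mollifiers of the Riemann zeta-function}, Mathematika 40 (1993), 71--87.

\bibitem{Gra} S. Graham, \emph{An asymptotic estimate related to Selberg's sieve}, J. Number Theory 10 (1978), 83--94.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

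\bibitem{Kim} H. H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, with Appendix 2 by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003), 139--183.

\bibitem{Lev} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. 13 (1974), 383--436.

\bibitem{Lic} J. D. Lichtman, \emph{Primes in arithmetic progressions to large moduli, and Goldbach beyond the square-root barrier}, arXiv:2309.08522.

\bibitem{MP} Y. Motohashi and J. Pintz, \emph{A smoothed GPY sieve}, Bull. Lond. Math. Soc. 40 (2008), 298--310.

\bibitem{Pas1} A. Pascadi, \emph{Smooth numbers in arithmetic progressions to large moduli}, arXiv:2304.11696.

\bibitem{Pas2} A. Pascadi, \emph{Large sieve inequalities for exceptional Maass forms and the greatest prime factor of $n^2+1$}, arXiv:2404.04239.

\bibitem{Pas3} A. Pascadi, \emph{Sums of Kloosterman fractions and applications}, arXiv:2611.34917.

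\bibitem{Rad} M. Radziwi\l{}\l{}, \emph{Limitations to mollifying $\zeta(s)$}, arXiv:1207.6583.

\bibitem{Tit} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Zha} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. (2) 179 (2014), 1121--1174.

\end{thebibliography}

\end{document}
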